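\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}

\title[Full support via Beurling's gap theorem]%
{Full support of semiclassical measures\\ via Beurling's gap theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Dyatlov and Jin that semiclassical measures on a compact
hyperbolic surface have full support, including their estimate for quasimodes. The proof uses neither the
fractal uncertainty principle nor a long time pseudodifferential calculus. Its uncertainty principle is an
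elementary case of Beurling's gap theorem, which we prove.
\end{abstract}

\maketitle

\addtocounter{section}{1}
\addcontentsline{toc}{section}{1. Introduction}

Let $M$ be a compact connected surface of curvature $-1$, let $\Delta\leq 0$ be its Laplacian, and
let $\Op_h$ be a fixed semiclassical quantization on $M$. A \emph{semiclassical measure} is a probability
measure $\mu$ on $T^*M$ for which there are $h_j\to 0$ and $L^2$-normalized solutions of
$-h_j^2\Delta u_j=u_j$ such that
$$
\langle \Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for every }a\in C_0^\infty(T^*M).
$$
Such a measure is carried by the cosphere bundle $S^*M$, see~\cite[Chapter~5]{Zw}.
This paper gives a new proof of the two main results of Dyatlov and Jin~\cite{DJ}. The first is

\begin{theo}
\label{t:support}
Every semiclassical measure gives positive mass to every nonempty open subset of $S^*M$.
\end{theo}

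By quantum ergodicity~\cite{Sh,Ze,CdV}, most eigenfunctions in any orthonormal basis equidistribute in $S^*M$.
Rudnick and Sarnak~\cite{RS} conjectured that all of them do. This is known for Hecke eigenfunctions on compact arithmetic
surfaces by the work of Lindenstrauss~\cite{Li}. The main constraints on $\mu$ valid on every $M$ are
Theorem~\ref{t:support} and the entropy bounds of Anantharaman and Anantharaman--Nonnenmacher~\cite{An,AN}.
See~\cite{No} for a recent survey.

The second result is an estimate which applies to arbitrary functions.

\begin{theo}
\label{t:estimate}
Let $a\in C_0^\infty(T^*M)$ be nonzero at some point of $S^*M$. There are $C,h_0>0$, depending only on
$M$ and $a$, such that for all $h\in(0,h_0)$ and $u\in H^2(M)$
\begin{equation}
\label{e:estimate}
\|u\|_{L^2}\leq C\|\Op_h(a)u\|_{L^2}+\frac{C\log(1/h)}{h}\big\|(-h^2\Delta-I)u\big\|_{L^2}.
\end{equation}
\end{theo}

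To deduce Theorem~\ref{t:support} for an open set $\mathcal U\subset S^*M$, choose $a$ as above with
$|a|\leq 1$ and $\supp a\cap S^*M\subset\mathcal U$. Then
$\mu(\mathcal U)\geq\int|a|^2\,d\mu=\lim\|\Op_{h_j}(a)u_j\|^2\geq C^{-2}$.

The proof in~\cite{DJ}, explained in~\cite{Dy} and extended to variable curvature in~\cite{DJN}, refines a
microlocal partition of unity into words of length almost $2\log(1/h)$. The words are handled with
the anisotropic calculus of Dyatlov--Zahl~\cite{DZ}. The norm of each word is bounded by the fractal
uncertainty principle of Bourgain--Dyatlov~\cite{BD}, and a further counting argument removes a logarithmic loss.
The fractal uncertainty principle is itself proved by iterating, over all scales, a unique continuation
estimate which rests on the Beurling--Malliavin theorem. Jin--Zhang~\cite{JZ} showed that an easier
version of the latter theorem suffices, and Jaye--Mitkovski~\cite{JM} studied related uniqueness estimates.
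Every proof of Theorem~\ref{t:support} known to us passes through the fractal uncertainty principle.

Our main observation is that no iteration is needed. A qualitative uniqueness theorem, applied once, gives
Theorem~\ref{t:estimate}. The one we use is a special case of Beurling's gap theorem~\cite{Be}, and it
is proved in~\S\ref{s:gap} in half a page. The only facts we quote are Hedlund's theorem on the density of horocycles
and textbook results: stationary phase, the principal symbol calculus, uniqueness of radial eigenfunctions,
and the finiteness of the logarithmic integral of a bounded holomorphic function.
On the other hand, we argue by contradiction and get no explicit value of $C$. We do not recover the
power decay in the fractal uncertainty principle, and we do not treat variable curvature.

Several ideas below come from earlier work. The use of the horocycle flow to find holes on all scales,
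and the plan of playing the two ends of a geodesic against each other, are from~\cite{DJ}.
The closest precedent for our uniqueness step is the unique continuation estimate of~\cite[\S3.3]{BD}.
The map $V$ in~\S\ref{s:lift} is the usual embedding of principal series representations,
written in terms of Helgason's transform~\cite{Hel}; for its use in this subject see~\cite{Ze,Re,AZ}.
Proposition~\ref{p:far} is a hyperbolic version of Fraunhofer diffraction, and it takes the place of the
Fourier integral operator in~\cite[Lemma~4.9]{DZ}. A different exact limit at a logarithmic time was
recently computed by Han~\cite{Han}, who used it to reformulate the conjecture of Rudnick and Sarnak.

\subsection{Outline of the proof}

Suppose that $u$ is an eigenfunction of frequency $r=1/h$ and that $\Op_h(a)u$ is negligible.
Each unit frame $g$ on $M$ gives upper half-plane coordinates $z=x+iy$. In these coordinates, the
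part of $u$ which travels straight down looks like $h^{1/2}y^{1/2-ir}T_g(x)$ for some profile~$T_g$.
In mean square over $g$, this profile is of size one and has the following two properties.
\begin{itemize}
\item $T_g$ is negligible directly below any point at which the downward covector lies in $\{a\neq0\}$.
Every long horocyclic arc has such points. Using the horocycles $y=\mathrm{const}$ at all heights, we find
that $T_g$ has holes on all scales.
\item Move the frame up the geodesic $x=0$ by the distance $\log(2/h)$ and turn it around.
The profile of the same wave in the new frame is the Fourier transform $\widehat T_g$.
Hence $\widehat T_g$ also has holes on all scales.
\end{itemize}
Beurling's theorem says that a distribution with these two properties is zero.

Since $T_g$ depends on $h$ and is controlled only on average, we use that theorem in dual form:
any test function is approximately the sum of a function supported in the holes of $T_g$ and the Fourier transform
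of a function supported in the holes of $\widehat T_g$. By compactness, finitely many such approximations,
all independent of $h$, serve for every $g$. Thus only boundedly many scales enter, and no logarithmic loss occurs.

\section{Preliminaries}

We assume that $M$ is orientable. The general case follows by lifting $u$ and $a$ to the double cover,
since a change of quantization changes $\Op_h(a)$ by $\mathcal O(h)$ in operator norm.
Our Fourier transform is the unitary one, $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$.

\subsection{The horocycle flow}

Let $\HH=\{z=x+iy\mid y>0\}$ be the hyperbolic plane, with area element $dA=y^{-2}dx\,dy$. Write
$$
G=\mathrm{PSL}_2(\RR),\quad M=\Gamma\backslash\HH,\quad X=\Gamma\backslash G.
$$
We regard functions on $M$ as $\Gamma$-invariant functions on $\HH$. The compact space $X$ has a measure $dg$,
invariant under the right action of $G$, which we normalize so that
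\begin{equation}
\label{e:measure}
\int_X w(gz)\,dg=\int_M w\,dA\quad\text{for all }w\in L^1(M),\ z\in\HH.
\end{equation}
For $z=x+iy$ let $p_z\in G$ be the map $\zeta\mapsto x+y\zeta$, and put $n_t:=p_{t+i}$.
The horocycle flow on $X$ is $g\mapsto gn_t$. Hedlund's theorem~\cite{Hed} states that each of its orbits is dense.
For an open set $\mathcal U\subset X$ and $g\in X$, put
$$
\Omega(g,\mathcal U):=\{x\in\RR\mid gp_{x+iy}\in\mathcal U\text{ for some }y>0\}.
$$

\begin{lemm}
\label{l:holes}
If $\mathcal U\neq\emptyset$, there is $\nu>0$ such that for all $g\in X$, every compact interval $I\subset\RR$
contains an interval of length $\nu|I|$ which lies in $\Omega(g,\mathcal U)$.
\end{lemm}

\begin{proof}
Choose a nonempty open set $\mathcal U'$ and $\delta>0$ with $\mathcal U'n_t\subset\mathcal U$ for $|t|\leq\delta$.
By Hedlund's theorem the sets $\mathcal U'n_{-t}$, $t\in\RR$, cover $X$. By compactness, those with $|t|\leq L$
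already do so for some $L$. Let $I$ have center $x$ and length $2(L+\delta)y$, and choose $|t_0|\leq L$ with
$gp_{x+iy}n_{t_0}\in\mathcal U'$. Since $p_{x+iy}n_t=p_{x+ty+iy}$, we have $x+ty\in I\cap\Omega(g,\mathcal U)$
whenever $|t-t_0|\leq\delta$. Take $\nu:=\delta/(L+\delta)$.
\end{proof}

\subsection{The Helgason transform and the lift}
\label{s:lift}

Let $P(z,b):=y/|z-b|^2$, $b\in\RR$, be the Poisson kernel. For $\Phi\in C_0^\infty(\HH)$, $s\in\RR$,
and $w\in L^2(M)$, define functions on $\RR$ and on $X$ by
$$
\mathcal F_s\Phi(b):=\frac1{\sqrt\pi}\int_\HH\Phi(z)P(z,b)^{\frac12+is}\,dA,\qquad
(w*\Phi)(g):=\int_\HH w(gz)\Phi(z)\,dA.
$$
Their $L^2$ norms are related through the spherical function
$$
\omega_s(z,z'):=\frac1\pi\int_\RR P(z,b)^{\frac12+is}P(z',b)^{\frac12-is}\,db.
$$
The identity $P(\gamma z,\gamma b)|\gamma'(b)|=P(z,b)$ shows that $\omega_s(\gamma z,\gamma z')=\omega_s(z,z')$
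for $\gamma\in G$. Thus $\omega_s(\bullet,i)$ is radial about $i$. It also solves $-\Delta f=(\frac14+s^2)f$ and equals 1 at $i$.
A smooth radial solution of this equation is determined by its value at the center, see~\cite[Introduction, \S4]{Hel}.
In particular $\omega_s$ is real. Since
\begin{equation}
\label{e:gram}
\langle\mathcal F_s\Phi,\mathcal F_s\Phi'\rangle_{L^2(\RR)}
=\iint\Phi(z)\overline{\Phi'(z')}\,\omega_s(z,z')\,dA(z)\,dA(z'),
\end{equation}
it follows that
\begin{equation}
\label{e:symmetry}
\|\mathcal F_s(\Phi\circ\gamma)\|_{L^2}=\|\mathcal F_s\Phi\|_{L^2}=\|\mathcal F_s\overline\Phi\|_{L^2}
\quad\text{for all }\gamma\in G.
\end{equation}

\begin{lemm}
\label{l:lift}
Let $u=\sum_k c_kv_k$ be a finite sum, where $\sum_k|c_k|^2=1$, the $v_k$ are orthonormal in $L^2(M)$, and
$-\Delta v_k=(\frac14+s_k^2)v_k$ with $s_k\in\RR$. There is a linear map $V:L^2(\RR)\to L^2(X)$ of norm at most~1
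such that for all $\Phi\in C_0^\infty(\HH)$ and $f\in L^2(\RR)$
\begin{align}
\label{e:lift-1}
\|u*\Phi-Vf\|_{L^2(X)}&\leq\max_k\|\mathcal F_{s_k}\Phi-f\|_{L^2(\RR)},\\
\label{e:lift-2}
\|u*\Phi\|_{L^2(X)}&\geq\min_k\|\mathcal F_{s_k}\Phi\|_{L^2(\RR)}.
\end{align}
\end{lemm}

\begin{proof}
The function $\int_X v_k(gz)\overline{v_\ell(gz')}\,dg$ is invariant under the diagonal action of $G$ on $(z,z')$.
In $z$ it solves the same equation as $v_k$, and by~\eqref{e:measure} it equals $\delta_{k\ell}$ at $(i,i)$.
By uniqueness of radial solutions it is $\delta_{k\ell}\,\omega_{s_k}(z,z')$. So~\eqref{e:gram} gives
$$
\langle v_k*\Phi,v_\ell*\Phi'\rangle_{L^2(X)}=\delta_{k\ell}\,\langle\mathcal F_{s_k}\Phi,\mathcal F_{s_k}\Phi'\rangle_{L^2(\RR)}.
$$
This implies~\eqref{e:lift-2}. It also shows that the maps $V_k:\mathcal F_{s_k}\Phi\mapsto v_k*\Phi$ are well defined
isometries with mutually orthogonal ranges. Extend each $V_k$ by continuity to the closure of its domain and by zero to the
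orthogonal complement. Then $V:=\sum_kc_kV_k$ has norm at most~1, and~\eqref{e:lift-1} holds because
$u*\Phi-Vf=\sum_kc_kV_k(\mathcal F_{s_k}\Phi-f)$.
\end{proof}

\section{Proof of Theorem~\ref{t:estimate}}

We reduce the theorem here to three propositions, which are proved in~\S\S\ref{s:control}--\ref{s:gap}.

\subsection{Reduction to a narrow spectral window}

Suppose that Theorem~\ref{t:estimate} is false for some $a$. Then for each integer $j\geq2$ there are
$h<1/j$ and $u\in H^2(M)$ of $L^2$ norm~1 which violate~\eqref{e:estimate} with $C=j$. With $r:=1/h$, this gives
$$
\|\Op_h(a)u\|_{L^2}\leq\frac1j,\qquad \|(\Delta+r^2)u\|_{L^2}\leq\frac r{j\log r}.
$$
The part of $u$ on which the eigenvalue of $-\Delta$ differs from $r^2$ by more than $r/(\sqrt j\log r)$ has norm at
most $j^{-1/2}$. We discard this part and normalize again. For large $j$ the new function $u$ has the form in
Lemma~\ref{l:lift} with $s_k>0$. Since $|s_k-r|\leq|s_k^2-r^2|/r$ and $\Op_h(a)$ is bounded uniformly in $h$, we have
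\begin{equation}
\label{e:bad}
\|u\|_{L^2}=1,\qquad\|\Op_h(a)u\|_{L^2}\to0,\qquad\max_k|s_k-r|\log r\to0.
\end{equation}
From now on limits are taken as $j\to\infty$, and $V$ is the map given by Lemma~\ref{l:lift}.
The objects $h,r,u,s_k,V$ depend on $j$. Amplitudes $\phi$ and subsets of $X$ never do.

\subsection{Wave packets and key statements}

To an amplitude $\phi\in C_0^\infty(\HH)$ we associate two wave packets and a profile:
$$
\Phi_\phi^\pm(z):=\sqrt r\,y^{\frac12\pm ir}\phi(z),\qquad
\Pi\phi(x):=\int_0^\infty\phi(x+iy)\,\frac{dy}y.
$$
If $\phi=f(x)\chi(y)$ and $\int\chi\,dy/y=1$, then $\Pi\phi=f$.

For $g\in X$ let $\kappa_\pm(g)\in S^*M$ be the image under $g$ of the covector $\mp dy$ at the point $i$.
Both maps $\kappa_\pm:X\to S^*M$ are diffeomorphisms, and $\kappa_\pm(gp_z)$ is the image under $g$ of the covector
$\mp d\log y$ at $z$. Define the nonempty open sets
$\mathcal U_\pm:=\{a\circ\kappa_\pm\neq0\}\subset X$ and the spaces of \emph{controlled amplitudes}
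$$
\mathcal D_\pm(g):=\{\phi\in C_0^\infty(\HH)\mid gp_z\in\mathcal U_\pm\text{ for all }z\in\supp\phi\}.
$$
For a fixed $\phi$, the condition $\phi\in\mathcal D_\pm(g)$ is open in $g$.

The first proposition says that $u$ is almost orthogonal to the packets with controlled amplitudes.

\begin{prop}
\label{p:control}
Let $\mathcal K\subset X$ be compact and let $\phi\in\mathcal D_\pm(g)$ for all $g\in\mathcal K$.
Then $\|u*\Phi_\phi^\pm\|_{L^2(\mathcal K)}\to0$.
\end{prop}

The second one compares packets placed at distance $\log(2r)$ from each other. Let $\sigma\in G$ be the involution
$$
\sigma z:=-2r/z,
$$
which exchanges $i$ and $2ri$. Note that $(u*(\Phi\circ\sigma))(g)=(u*\Phi)(g\sigma)$.

\begin{prop}
\label{p:far}
Let $\phi\in C_0^\infty(\HH)$ and let $r,s\to\infty$ with $|s-r|\log r\to0$. Then in $L^2(\RR)$
\begin{align}
\label{e:near}
e^{i\pi/4}\,\mathcal F_s\Phi_\phi^+&\to\Pi\phi,\\
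\label{e:far}
(2r)^{ir}\,\mathcal F_s(\Phi_\phi^-\circ\sigma)&\to\widehat{\Pi\phi}.
\end{align}
\end{prop}

The third one is the uncertainty principle. It does not involve $h$.

\begin{prop}
\label{p:dense}
For any $g_+,g_-\in X$, the functions $\Pi\phi^++\widehat{\Pi\phi^-}$ with $\phi^\pm\in\mathcal D_\pm(g_\pm)$
are dense in the Schwartz space $\mathcal S(\RR)$.
\end{prop}

\subsection{End of the proof of Theorem~\ref{t:estimate}}

By~\eqref{e:bad}, the limits in Proposition~\ref{p:far} hold for $s=s_k$, uniformly in $k$.
Hence~\eqref{e:lift-1} gives, for each fixed $\phi$,
\begin{align}
\label{e:V-near}
V(\Pi\phi)(g)&=e^{i\pi/4}(u*\Phi_\phi^+)(g)+o(1)_{L^2(X)},\\
\label{e:V-far}
V(\widehat{\Pi\phi})(g)&=(2r)^{ir}(u*\Phi_\phi^-)(g\sigma)+o(1)_{L^2(X)}.
\end{align}
Fix $f_0\in C_0^\infty(\RR)$ with $\|f_0\|_{L^2}=1$. It has the form $\Pi\phi$, so by~\eqref{e:lift-2},
\eqref{e:near}, and~\eqref{e:V-near}
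\begin{equation}
\label{e:lower}
\|Vf_0\|_{L^2(X)}\geq1-o(1).
\end{equation}
We will contradict this bound.

Let $(e_n)_{n\geq0}$ be the orthonormal basis of Hermite functions, and put
$$
\|f\|_*^2:=\sum_n(1+n)^2|\langle f,e_n\rangle|^2,\qquad
W:=\Big(\sum_n(1+n)^{-2}|Ve_n|^2\Big)^{1/2}.
$$
The norm $\|f\|_*=\frac12\|(1+x^2-\partial_x^2)f\|_{L^2}$ is continuous on $\mathcal S(\RR)$.
From $\|V\|\leq1$ and the Cauchy--Schwarz inequality we get, for each $f\in\mathcal S(\RR)$,
\begin{equation}
\label{e:majorant}
\|W\|_{L^2(X)}\leq2,\qquad|Vf|\leq\|f\|_*W\quad\text{almost everywhere on }X.
\end{equation}

For each $(g_+,g_-)\in X\times X$, Proposition~\ref{p:dense} gives $\phi^\pm\in\mathcal D_\pm(g_\pm)$ such that
$\Pi\phi^++\widehat{\Pi\phi^-}$ is within $\frac14$ of $f_0$ in the norm $\|\bullet\|_*$. The amplitudes $\phi^\pm$
remain controlled on compact neighborhoods of $g_\pm$. Since $X\times X$ is compact, we can cover it by finitely
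many products $\mathcal K_m^+\times\mathcal K_m^-$ of compact sets, and find amplitudes $\phi_m^\pm$, so that
$$
\phi_m^\pm\in\mathcal D_\pm(g)\quad\text{for all }g\in\mathcal K_m^\pm,\qquad
\big\|f_0-\Pi\phi_m^+-\widehat{\Pi\phi_m^-}\big\|_*\leq\tfrac14.
$$
None of these choices depends on $j$. For each $j$ and $g$, the pair $(g,g\sigma)$ lies in one of the products.
Therefore by~\eqref{e:majorant}, for almost every $g$,
$$
|Vf_0(g)|\leq\tfrac14W(g)+\sum_m\Big(\mathbf 1_{\mathcal K_m^+}(g)\,|V(\Pi\phi_m^+)(g)|
+\mathbf 1_{\mathcal K_m^-}(g\sigma)\,|V(\widehat{\Pi\phi_m^-})(g)|\Big).
$$
Take $L^2(X)$ norms and use~\eqref{e:V-near}, \eqref{e:V-far}, and the invariance of $dg$ under $g\mapsto g\sigma$:
$$
\|Vf_0\|_{L^2(X)}\leq\tfrac12+\sum_{m,\pm}\big\|u*\Phi^\pm_{\phi_m^\pm}\big\|_{L^2(\mathcal K_m^\pm)}+o(1).
$$
The finite sum tends to zero by Proposition~\ref{p:control}. This contradicts~\eqref{e:lower} and proves
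Theorem~\ref{t:estimate}.

\section{The controlled region}
\label{s:control}

We prove Proposition~\ref{p:control}, starting with a Bessel inequality for the wave packets.

\begin{lemm}
\label{l:bessel}
For each $\phi\in C_0^\infty(\HH)$ there is $C$ such that
$\|w*\Phi_\phi^\pm\|_{L^2(X)}\leq C\|w\|_{L^2(M)}$ for all $w\in L^2(M)$ and $r\geq1$.
\end{lemm}

\begin{proof}
Let $k_\theta\in G$, $\theta\in\mathbb S^1$, be the rotation about $i$ by the angle $\theta$, and let
$D\supset\supp\phi$ be a closed hyperbolic disk centered at $i$. The function
$\Phi_\theta:=\Phi_\phi^\pm\circ k_\theta^{-1}$ is supported in $D$. It equals $\sqrt r\,e^{\pm ir\psi_\theta}$ times a smooth
amplitude independent of $r$, where $\psi_\theta(z):=\log\Im(k_\theta^{-1}z)$.

The gradient $\nabla\psi_\theta(z)$ is the unit vector at $z$ which points to the boundary point $k_\theta\infty$.
So $\theta\mapsto\nabla\psi_\theta(z)$ is a diffeomorphism of circles, depending smoothly on $z$. Consequently the
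functions $(\psi_\theta-\psi_{\theta'})/|\theta-\theta'|$, where $|\theta-\theta'|$ is the distance in $\mathbb S^1$,
are bounded in $C^3(D)$ and have gradients bounded away from zero on $D$. Two integrations by parts give
$$
|\langle\Phi_\theta,\Phi_{\theta'}\rangle|\leq Cr(1+r|\theta-\theta'|)^{-2}.
$$
By Schur's test this kernel defines an operator on $L^2(\mathbb S^1)$ which is bounded uniformly in $r$.
That operator is $SS^*$, where $SF(\theta):=\int_DF\,\Phi_\theta\,dA$, so $S$ is uniformly bounded as well.
For $F(z):=w(gz)$ this reads
$$
\int_{\mathbb S^1}|(w*\Phi_\phi^\pm)(gk_\theta)|^2\,d\theta\leq C\int_D|w(gz)|^2\,dA.
$$
Integrating over $g\in X$ and using~\eqref{e:measure}, we get
$2\pi\|w*\Phi_\phi^\pm\|^2\leq C\vol(D)\|w\|^2$.
\end{proof}

We also need the action of a pseudodifferential operator on a WKB state. If $B$ is a semiclassical operator on $M$ with
principal symbol $\beta\in C_0^\infty(T^*M)$, then
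\begin{equation}
\label{e:wkb}
B(c\,e^{i\psi/h})=\beta(\bullet,d\psi)\,c\,e^{i\psi/h}+\mathcal O(h)_{L^2}.
\end{equation}
The remainder is uniform when the amplitude $c$ and the real phase $\psi$, defined near $\supp c$, range over bounded
subsets of $C^\infty$. This is the leading term of stationary phase, see~\cite[Chapters~3, 4, and~14]{Zw}.

\begin{proof}[Proof of Proposition~\ref{p:control}]
By a partition of unity we may assume that $\supp\phi$ has diameter less than the injectivity radius of $M$.
Then $(w*\Phi_\phi^\pm)(g)=\langle w,\Psi_g\rangle_{L^2(M)}$, where $\Psi_g$ is the function
$\overline{\Phi_\phi^\pm}\circ g^{-1}$ transplanted to $M$. It is $h^{-1/2}$ times a WKB state with phase
$\mp\log\Im(g^{-1}\bullet)$. The amplitude and the phase are bounded in $C^\infty$ uniformly in $g$. Over the support of the
amplitude, the differential of the phase consists of the covectors $\kappa_\pm(gp_z)$, $z\in\supp\phi$.

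For $g\in\mathcal K$ all these covectors lie in one compact subset of $\{a\neq0\}$. Choose $q\in C_0^\infty(T^*M)$ with
$qa=1$ on that set and put $B:=\Op_h(q)\Op_h(a)$. Applying~\eqref{e:wkb} to $B^*$, we get
$\|B^*\Psi_g-\Psi_g\|_{L^2}\leq Ch^{1/2}$ for $g\in\mathcal K$. Thus
$u*\Phi_\phi^\pm=(Bu)*\Phi_\phi^\pm+\mathcal O(h^{1/2})$ uniformly on $\mathcal K$. By Lemma~\ref{l:bessel} and~\eqref{e:bad},
$$
\|u*\Phi_\phi^\pm\|_{L^2(\mathcal K)}\leq C\|\Op_h(a)u\|_{L^2}+Ch^{1/2}\to0.\qedhere
$$
\end{proof}

\section{Near and far fields}
\label{s:far}

We prove Proposition~\ref{p:far}. The factors $y^{\pm i(r-s)}$ below converge to~1 with all derivatives on $\supp\phi$.

\begin{proof}[Proof of~\eqref{e:near}]
By definition,
$$
\mathcal F_s\Phi_\phi^+(b)=\sqrt{\frac r\pi}\iint e^{-is\Theta}\,\frac{y^{i(r-s)}\phi(z)}{y\,|z-b|}\,dx\,dy,\qquad
\Theta:=\log\Big(1+\frac{(x-b)^2}{y^2}\Big).
$$
Fix $b_0$ such that $|x|\leq b_0-1$ on $\supp\phi$.

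For $|b|\leq b_0$ we use stationary phase in $x$. The only critical point is $x=b$, where $\Theta=0$ and
$\partial_x^2\Theta=2/y^2$. Hence, uniformly in $|b|\leq b_0$,
$$
\mathcal F_s\Phi_\phi^+(b)=e^{-i\pi/4}\sqrt{\frac rs}\int_0^\infty y^{i(r-s)}\phi(b+iy)\,\frac{dy}y+\mathcal O(r^{-1})
\ \to\ e^{-i\pi/4}\,\Pi\phi(b).
$$

For $|b|\geq b_0$ we have $\Pi\phi(b)=0$. On $\supp\phi$ the derivative
$\partial_y\Theta=-2(x-b)^2/(y|z-b|^2)$ is bounded away from zero and $\partial_y^2\Theta$ is bounded, uniformly in such $b$.
The amplitude and its $y$-derivative are $\mathcal O(|b|^{-1})$. One integration by parts in $y$ gives
$\mathcal F_s\Phi_\phi^+(b)=\mathcal O(r^{-1/2}|b|^{-1})$, which tends to zero in $L^2(\{|b|\geq b_0\})$.
\end{proof}

\begin{proof}[Proof of~\eqref{e:far}]
We have $P(\sigma z,b)=\frac y{2r}\big|1+\frac{bz}{2r}\big|^{-2}$. The change of variables $z\mapsto\sigma z$ therefore gives
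\begin{equation}
\label{e:fraunhofer}
(2r)^{ir}\mathcal F_s(\Phi_\phi^-\circ\sigma)(b)=\frac{(2r)^{i(r-s)}}{\sqrt{2\pi}}
\iint y^{i(s-r)}\phi(z)\,\Big|1+\frac{bz}{2r}\Big|^{-1-2is}\,\frac{dx\,dy}y.
\end{equation}
The factor $(2r)^{i(r-s)}$ tends to~1 because $|s-r|\log r\to0$. This is the only place where the logarithm
in~\eqref{e:estimate} is needed. For bounded $b$ and $z$,
$$
\log\Big|1+\frac{bz}{2r}\Big|=\frac{bx}{2r}+\mathcal O(r^{-2}),\quad\text{so}\quad
\Big|1+\frac{bz}{2r}\Big|^{-1-2is}\to e^{-ibx}.
$$
Thus~\eqref{e:fraunhofer} converges to $\widehat{\Pi\phi}(b)$ locally uniformly in $b$.

The norms converge too. Indeed, $\overline{\Phi_\phi^-}=\Phi_{\bar\phi}^+$, so by~\eqref{e:symmetry} and~\eqref{e:near}
$$
\|\mathcal F_s(\Phi_\phi^-\circ\sigma)\|_{L^2}=\|\mathcal F_s\Phi_{\bar\phi}^+\|_{L^2}\to\|\Pi\phi\|_{L^2}=\|\widehat{\Pi\phi}\|_{L^2}.
$$
It follows that~\eqref{e:fraunhofer} is bounded in $L^2(\RR)$ and converges weakly. Weak convergence together with
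convergence of norms is strong convergence.
\end{proof}

\section{Beurling's gap theorem}
\label{s:gap}

\subsection{The gap theorem for dyadic holes}

The next statement is a special case of Beurling's theorem~\cite{Be}, written for tempered distributions.
The method of proof is classical; see~\cite[Chapter~VII]{Ko} and~\cite{Po} for the general theorem.
We use the following consequence of Jensen's formula~\cite[Theorem~17.17]{Ru}.
If $F\not\equiv0$ is bounded and holomorphic in the upper or lower half-plane, and continuous up to $\RR$, then
\begin{equation}
\label{e:log}
\int_\RR\frac{\log|F(\xi)|}{1+\xi^2}\,d\xi>-\infty.
\end{equation}

\begin{prop}
\label{p:beurling}
Let $T\in\mathcal S'(\RR)$ vanish on a nonempty open interval. Assume that for some $\nu>0$ and every integer $n\geq0$,
the distribution $\widehat T$ vanishes on an open interval $J_n\subset[2^n,2^{n+1}]$ of length $\nu2^n$. Then $T=0$.
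\end{prop}

\begin{proof}
A translation of $T$ does not change $\supp\widehat T$, so we may assume that $T=0$ on $(-2\delta,2\delta)$ for some $\delta>0$.
Write $J_n=(\xi_n-4\rho_n,\xi_n+4\rho_n)$, where $\rho_n=\nu2^{n-3}$.

We first regularize. Take $\chi\in C_0^\infty((-\delta,\delta))$ and $\eta\not\equiv0$ with
$\widehat\eta\in C_0^\infty((-1,1))$, and put $f:=\eta\cdot(T*\chi)$, where $*$ is now convolution on $\RR$.
Then $f\in\mathcal S(\RR)$ and $f=0$ on $(-\delta,\delta)$. Since $\supp\widehat f\subset\supp\widehat T+[-1,1]$,
we also have $\widehat f=0$ on $(\xi_n-3\rho_n,\xi_n+3\rho_n)$ for large $n$. It suffices to show that $f=0$.
Indeed, $\eta$ is real analytic, so this gives $T*\chi=0$ for all such $\chi$, and hence $T=0$.

Multiplying $f$ by a positive constant, we may assume that $\|f\|_{L^1}\leq1$. Define
$$
F_+(\zeta):=\int_{-\infty}^{-\delta}e^{-ix\zeta}f(x)\,dx,\qquad
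F_-(\zeta):=-\int_\delta^\infty e^{-ix\zeta}f(x)\,dx.
$$
The function $F_\pm$ is holomorphic in $\{\pm\Im\zeta>0\}$, continuous up to $\RR$, and satisfies
$$
|F_\pm(\zeta)|\leq e^{-\delta|\Im\zeta|},\qquad F_+-F_-=\sqrt{2\pi}\,\widehat f\quad\text{on }\RR.
$$
For large $n$, Morera's theorem shows that $F_+$ and $F_-$ join to form one holomorphic function $F$ in the disk
$|\zeta-\xi_n|<3\rho_n$. Since $\log|F|$ is subharmonic, for real $\xi$ with $|\xi-\xi_n|\leq\rho_n$ we get
$$
\log|F_\pm(\xi)|\leq\frac1{2\pi}\int_0^{2\pi}\log|F(\xi+\rho_ne^{i\theta})|\,d\theta\leq-\frac2\pi\,\delta\rho_n.
$$
So for all large $n$
$$
\int_{\xi_n-\rho_n}^{\xi_n+\rho_n}\frac{\log|F_\pm(\xi)|}{1+\xi^2}\,d\xi\leq-\frac{4\delta\rho_n^2}{\pi(1+4^{n+1})}\leq-c,
$$
with $c>0$ independent of $n$. These intervals are disjoint, and $\log|F_\pm|\leq0$ on all of $\RR$.
Hence the integral in~\eqref{e:log} equals $-\infty$ for both $F_+$ and $F_-$. Both functions therefore vanish, and $f=0$.
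\end{proof}

\subsection{Proof of Proposition~\ref{p:dense}}

The functions in question form a linear subspace of $\mathcal S(\RR)$. By the Hahn--Banach theorem, it suffices to show
that any $T\in\mathcal S'(\RR)$ which annihilates this subspace is zero. For such $T$ we have
$T(\Pi\phi)=0$ for $\phi\in\mathcal D_+(g_+)$, and $\widehat T(\Pi\phi)=0$ for $\phi\in\mathcal D_-(g_-)$.

Let $x_0\in\Omega(g_\pm,\mathcal U_\pm)$. The open set $\{z\mid g_\pm p_z\in\mathcal U_\pm\}$ contains an open rectangle
$I\times I'$ with $x_0\in I$. Using amplitudes $f(x)\chi(y)$ with $\chi\in C_0^\infty(I')$, we see that every
$f\in C_0^\infty(I)$ equals $\Pi\phi$ for some $\phi\in\mathcal D_\pm(g_\pm)$. Therefore
$$
T=0\quad\text{on }\Omega(g_+,\mathcal U_+),\qquad\widehat T=0\quad\text{on }\Omega(g_-,\mathcal U_-).
$$
By Lemma~\ref{l:holes}, the first set contains an interval, and the second contains an interval of length $\nu2^n$ inside
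each $[2^n,2^{n+1}]$. Proposition~\ref{p:beurling} gives $T=0$. \qed

\end{document}
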